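\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
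\newcommand{\cY}{\mathcal Y}

\title[Hermite--Einstein metrics over non-Archimedean fields]
{A Donaldson--Uhlenbeck--Yau Theorem over Non-Archimedean Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a complete non-Archimedean field,
polarized by an ample line bundle with a continuous semipositive metric. We
call a metric on a vector bundle Hermite--Einstein if the slope inequality for
every subsheaf holds as an inequality of measures on the Berkovich space of
$X$. Over $\mathbb C$ this condition is the usual equation. For piecewise
linear metrics it is semistability of graded reductions, the notion of
harmonicity used by Haiden--Katzarkov--Kontsevich--Pandit. We prove that
polystable bundles carry Hermite--Einstein metrics and that bundles carrying
one are semistable. Over a discretely valued field of residue characteristic
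zero this holds for every continuous semipositive metric, including the
non-Archimedean Calabi--Yau metric. For Fubini--Study metrics, and for all
metrics on curves, it holds over every nontrivially valued field; if the field
is algebraically closed, existence is then equivalent to semistability. The
proof minimizes a Donaldson functional that is exactly modular on the lattice
of metrics. Its coercivity is proved first on curves, and is then carried from
one K\"ahler metric to another by Langton modifications and Bogomolov's
inequality on the components of a special fiber.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $K$ be a field that is complete for a nontrivial non-Archimedean absolute
value. Let $X$ be a smooth, geometrically connected projective variety of
dimension $n\geq1$ over $K$, with Berkovich analytification $X^\an$. Fix an
ample line bundle $L$ and put $V=(L^n)$. The \emph{slope} of a nonzero
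torsion-free sheaf $F$ is
\[
 \lambda(F)=\frac{c_1(F)\cdot L^{n-1}}{V\,\rk F}.
\]
A vector bundle $E$ is \emph{semistable} if $\lambda(F)\leq\lambda(E)$ for all
nonzero $F\subseteq E$. In this paper \emph{stable} means geometrically
stable: over an algebraic closure of $K$, the inequality is strict whenever
$0<\rk F<\rk E$. A \emph{polystable} bundle is a direct sum of stable bundles
of equal slope.

A metric on $L$ is \emph{Fubini--Study} if it comes from a globally generated
model of a power of $L$. It is \emph{continuous semipositive} if it is a
uniform limit of such metrics. The curvature $\omega$ of a continuous
semipositive metric plays the role of a K\"ahler form, and $\omega^n$ is a
measure of mass $V$ on $X^\an$. The passage to limits is essential, since the
solutions of the non-Archimedean Monge--Amp\`ere equation \cite{BFJ} usually
come from no model.

Over $\mathbb C$, the theorems of Narasimhan--Seshadri, Donaldson, and
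Uhlenbeck--Yau \cite{NS,Do85,Do87,UY} show that $E$ is polystable exactly when
it has a Hermite--Einstein metric $h$. The Hermite--Einstein equation is
equivalent to the family of inequalities
\begin{equation}\label{eq:HE}
 c_1(F,h|_F)\wedge\omega^{n-1}\leq\lambda(E)\,\rk F\cdot\omega^n
 \qquad\text{for all saturated }F\subseteq E.
\end{equation}
Indeed, the equation implies \eqref{eq:HE} because curvature decreases in
subbundles. Conversely, line subsheaves whose second fundamental form vanishes
at a given point bound the mean curvature above by the Einstein constant, and
integrating its trace forces equality. Condition \eqref{eq:HE} involves only
metrized line bundles, so it makes sense on $X^\an$. We take it as the
definition of a Hermite--Einstein metric there
(Definition~\ref{def:HE}).

The earliest non-Archimedean result in this direction is Langton's semistable
reduction theorem \cite{Langton}. It corresponds to the case in which $K$ is
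discretely valued and $\omega$ comes from an ample line bundle on a smooth
model. Haiden, Katzarkov, Kontsevich, and Pandit (HKKP) have proposed a
categorical K\"ahler geometry over Archimedean and non-Archimedean fields,
with coherent sheaves as a principal example. They ask for a notion of
harmonic metric whose existence follows from polystability and implies
semistability \cite[Section~1.3]{HKKP}. They establish these implications for
quiver representations over spherically complete fields
\cite[Theorem~6.23]{HKKP}, and Ben-Bassat \cite{BB} extends them to all
complete fields. HKKP also prove a categorical Langton theorem for a fixed
degeneration whose central fiber has a twist-invariant stability condition.

Secondary characteristic classes for models of vector bundles were
constructed by Gillet and Soul\'e \cite{GS}. Zhang \cite{Zh2,Zh3} studies a
local energy for polarized fibrations which, for $\mathbb P(E)$, extends
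Donaldson's functional to a larger class of metrics than ours. He derives
lower bounds from global height inequalities, and conjectures a lower bound
over every complete discretely valued field. We are not aware of an earlier
existence theorem for bundles of higher rank on general varieties with
arbitrary reduction. We prove the following.

\begin{theorem}\label{thm:main}
Let $\omega$ be the curvature of a continuous semipositive metric on $L$.
Assume one of the following.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item The field $K$ is discretely valued, of residue characteristic zero.
\item The metric is Fubini--Study, or $n=1$.
\end{enumerate}
Then, for every vector bundle $E$ on $X$,
\[
 \begin{aligned}
 E\text{ is polystable}
 &\Longrightarrow E\text{ admits a Hermite--Einstein metric for }\omega\\
 &\Longrightarrow E\text{ is semistable}.
 \end{aligned}
\]
\end{theorem}

In case (B) we determine exactly which bundles admit such a metric. The answer
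differs from the complex one.

\begin{theorem}\label{thm:exact}
Assume \textup{(B)}, and let $K$ be algebraically closed, of any
characteristic and residue characteristic. Then $E$ is semistable if and only
if it admits a bounded Hermite--Einstein metric. If $n=1$, the metric can be
chosen continuous.
\end{theorem}

In case (A) our metrics are integrable in the sense of
Definition~\ref{def:integrable}, and we do not prove that they are bounded.
When $n\geq2$, limits of Fubini--Study metrics over fields outside (A) are not
treated. Uniqueness fails already in Langton's setting; see
Section~\ref{sec:examples}.

The argument has three steps. First we define a Donaldson functional $M$ by
choosing a flag in $E$ and adding the energies of the resulting line bundles.
The sum does not depend on the flag (Proposition~\ref{prop:flag}): no second
fundamental form appears. The maximum of two ultrametric norms is a norm, so
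metrics form a lattice, and flag independence gives
\[
 M(h\vee h')+M(h\wedge h')=M(h)+M(h').
\]
This identity takes the place of a compactness theorem. When $M$ is coercive,
the upper limit of a minimizing sequence yields a solution of \eqref{eq:HE}
(Section~\ref{sec:minimizers}). Submodularity plays a similar role in discrete
convex analysis on buildings \cite{Hirai}.

Next we prove coercivity on curves (Section~\ref{sec:curves}). We round a
metric to a model at bounded cost and apply Deligne's Riemann--Roch theorem.
We then use the Gieseker--Simpson stability inequality, together with a
summation over gaps between norm weights as in \cite[Theorem~3.5]{BB}.
Restriction to a generic curve gives coercivity for every Fubini--Study
metric, with constants that depend on that metric.

Finally we show that the constants depend only on the supremum norm of the
K\"ahler potential (Theorem~\ref{thm:uniform}). The model for this step is
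Donaldson's comparison of functionals at metrics of bounded mean curvature
\cite{Do85,Do87}. In place of the heat flow we use Langton modifications on a
highly ramified cover of a model. Their effect on Harder--Narasimhan slopes is
limited by the normal bundle of the divisor, as in the work of Chen and Sun
\cite{CS}, and the ramification makes this error small.

\section{Metrics, flags, and the Donaldson functional}\label{sec:prelim}

\subsection{Model forms and the Dirichlet pairing}

Write $K^\circ$ for the valuation ring and put $\Lambda=\Q\cdot\ln|K^\times|$.
Our references for metrized line bundles are \cite[Sections~5, 7, 8]{BE} and
\cite{GM}. Model metrics and model functions always have rational
coefficients. A \emph{model form} is the curvature of a model metric, with the
sign convention
\[
 c_1(A,e^u\|\cdot\|)=c_1(A,\|\cdot\|)-dd^cu.
\]
A \emph{modification} is a projective birational morphism $X'\to X$ with $X'$
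integral. The following standard facts hold on every modification.

\begin{enumerate}[label=(M\arabic*)]
\item The product of $n$ model forms is a signed measure on finitely many
divisorial points, whose mass is the intersection number. It is multilinear,
positive for semipositive factors, and compatible with ground field extension
and the projection formula. The integral
$\int f\,dd^cg\wedge\alpha_2\wedge\dots\wedge\alpha_n$ is symmetric in the
model functions $f,g$.
\item The product is local \cite{CLD}. In particular, it vanishes on an open
set where one of the line bundles locally has a section of norm one.
\item The product extends by weak continuity to continuous semipositive
factors, and it gives no mass to proper subvarieties \cite{CLT}. We therefore
regard these measures as measures on $X^\an$.
\end{enumerate}

Fix a Fubini--Study metric on $L$, with curvature $\omega_0$. Another metric on
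$L$ has \emph{potential} $\psi$ if it is $e^{-\psi}$ times this one; its
curvature is then $\omega_0+dd^c\psi$. Throughout, $\Theta$ denotes a product
of $n-1$ curvatures of continuous semipositive metrics on $L$. For model
functions put
\[
 D(f,g)=-\int f\,dd^cg\wedge\Theta,\qquad D(f)=D(f,f).
\]
The local Hodge index theorem \cite[Theorem~2.1]{YZ} gives $D(f)\geq0$, and
hence the Cauchy--Schwarz inequality.

Every model form is a difference of semipositive ones. Thus a product of fixed
model forms with curvatures of semipositive metrics on $L$ has total variation
bounded independently of those metrics. A \emph{test measure} is a measure
$\eta\wedge\Theta$, where $\eta$ is the curvature of a Fubini--Study metric on
$L$. Every model function $f$ on $X$ is a multiple of a difference of
Fubini--Study potentials, so $|dd^cf\wedge\Theta|$ is dominated by a multiple
of a test measure.

\subsection{Piecewise linear metrics}

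Let $E$ be a vector bundle of rank $r$ on $X$ or on a modification of $X$. In
the latter case, slopes and stability refer to the corresponding reflexive
sheaf on $X$. A \emph{metric} on $E$ is a family of ultrametric norms $h_x$ on
the fibers $E\otimes\cH(x)$.

\begin{definition}
A metric $h$ is \emph{piecewise linear} (PL) if the analytic space has a finite
cover by strictly affinoid domains, on each of which $E$ has a frame
$e_1,\dots,e_r$ that is orthogonal at every point and satisfies
$h(e_i)=|a_i|^{1/m}$ for some units $a_i$ and some $m\geq1$.
\end{definition}

In rank one these are the model metrics \cite[Section~2]{GM}. By Raynaud's
theorem, the cover is refined by a formal open cover of any sufficiently high
model. We call such a model \emph{adapted} to $h$.

\begin{lemma}\label{lem:operations}
PL metrics are preserved by pullback, orthogonal sums, multiplication by $e^f$
for a model function $f$, restriction to a subbundle $F$, and passage to
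$E/F$. Moreover, $\det h=\det(h|_F)\otimes\det(h/F)$.
\end{lemma}
\begin{proof}
Only the assertions about $F$ need proof. Let $v=\sum c_je_j$ be a nowhere
vanishing local section of $F$. Subdivide the domain according to the index
$j$ for which $|c_j|h(e_j)$ is largest. On the $j$th piece $c_j$ is a unit,
and replacing $e_j$ by $v$ gives another orthogonal frame, as in
\cite[Lemma~2.5]{BB}. Induction gives orthogonal frames adapted to $F$.
\end{proof}

For two PL metrics on $E$ put
\[
 (h\vee h')(v)=\max\{h(v),h'(v)\},\qquad
 (h\wedge h')(v)=\inf_{v=a+b}\max\{h(a),h'(b)\}.
\]
These are the metrics induced by $h\oplus h'$ on the ends of the diagonal
sequence
\begin{equation}\label{eq:diagonal}
 0\longrightarrow E\longrightarrow E\oplus E\longrightarrow E\longrightarrow0,
\end{equation}
so they are PL. We also use two variants, for a subbundle $F$ and a PL metric
$g$.
\begin{enumerate}[label=(E\arabic*)]
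\item If $g\leq h|_F$ is a metric on $F$, let $h\wedge g$ be the quotient of
$h\oplus g$ under $E\oplus F\to E$. It induces $g$ on $F$ and $h/F$ on $E/F$.
\item If $g\geq h/F$ is a metric on $E/F$, let $h\vee g$ be the restriction of
$h\oplus g$ along $E\to E\oplus E/F$. It induces $h|_F$ on $F$ and $g$ on
$E/F$.
\end{enumerate}

For arbitrary metrics $h,g$, let $\rho_1\leq\dots\leq\rho_r$ be the logarithmic
relative spectrum of $h_x$ with respect to $g_x$. Define functions of $x$ by
\[
 d(h,g)=\sum_i|\rho_i|,\qquad
 \ell_F(h,g)=\ln\frac{\det(h|_F)}{\det(g|_F)}.
\]
On each fiber $d$ is a complete distance \cite[Proposition~1.8 and
Theorem~3.1]{BE}. We have $e^{-d}g\leq h\leq e^dg$, hence $|\ell_F|\leq rd$.
Also $|\ell_E|\leq d$, and $\ell_E(h,g)=d(h,g)$ if $h\geq g$. For PL metrics,
$d(h,g)=\ell_E(h\vee g,h\wedge g)$ is a model function. A metric is
\emph{bounded} if it lies at bounded distance from a PL metric. The continuous
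metrics of Theorem~\ref{thm:exact} will be uniform limits of PL metrics.

\subsection{The Hermite--Einstein condition}

\begin{definition}\label{def:integrable}
A metric $h$ is \emph{integrable} if, for every test measure $\sigma$, there
are PL metrics $g$ on modifications of $X$ for which the upper integral
$\int d(h,g)\,d\sigma$ is arbitrarily small.
\end{definition}

Let $h$ be integrable and let $F\subseteq E$ be saturated. Then $F$ extends to
a subbundle on some modification. For every PL metric $g$, the function
$\ell_F(h,g)$ is integrable for all test measures. For a model function $f$ on
$X$ put
\begin{equation}\label{eq:weak}
 \int f\,c_1(F,h)\wedge\Theta
 :=\int f\,c_1(F,g)\wedge\Theta-\int\ell_F(h,g)\,dd^cf\wedge\Theta.
\end{equation}
By symmetry of $D$, this does not depend on $g$.

\begin{definition}\label{def:HE}
Let $\Theta=\omega^{n-1}$. An integrable metric $h$ is \emph{Hermite--Einstein}
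for $\omega$ if \eqref{eq:HE} holds when tested against every nonnegative model
function on $X$.
\end{definition}

\begin{lemma}\label{lem:easy}
If $h$ is Hermite--Einstein, then $E$ is semistable, each
$c_1(F,h)\wedge\omega^{n-1}$ is a signed Radon measure, and
$c_1(E,h)\wedge\omega^{n-1}=r\lambda(E)\,\omega^n$.
\end{lemma}
\begin{proof}
The difference of the two sides of \eqref{eq:HE} is a positive functional on
the model functions, which are dense in $C^0(X^\an)$. It is therefore a
positive measure. By \eqref{eq:weak} its mass is
$V\rk F\,(\lambda(E)-\lambda(F))$, which vanishes for $F=E$.
\end{proof}

\subsection{The Donaldson functional}

Fix $\lambda\in\Q$, and let $h,g$ be PL metrics on $E$. A full flag in the
generic fiber of $E$ becomes a flag of subbundles on some modification. Let
$A_1,\dots,A_r$ be its graded pieces, with induced metrics $h_i$ and $g_i$. Put
\[
 u_i=\ln(h_i/g_i),\qquad \alpha_i=c_1(A_i,g_i)-\lambda\omega_0,\qquad
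 \beta_i=\alpha_i-dd^cu_i,
\]
and define
\begin{equation}\label{eq:M}
 M(h,g)=\sum_{i=1}^r\Bigl(\int u_i\,\alpha_i\wedge\Theta+\tfrac12D(u_i)\Bigr)
 =\frac12\sum_{i=1}^r\int u_i\,(\alpha_i+\beta_i)\wedge\Theta.
\end{equation}

\begin{proposition}\label{prop:flag}
The number $M(h,g)$ does not depend on the flag.
\end{proposition}
\begin{proof}
By continuity we may assume that $\Theta$ is a product of model forms. The term
containing $\lambda$ depends only on $\sum u_i=\ell_E(h,g)$, so we may take
$\lambda=0$. Any two flags are joined by a chain in which consecutive flags
differ in one member. It thus suffices to treat a bundle $E$ of rank two with
distinct line subbundles $A$ and $B$.

For a line bundle $P$ built from $A$, $B$, and $\det E$, let $\alpha_P$ and
$\beta_P$ be its curvatures for $g$ and $h$. Let $u_P$ be the logarithm of the
ratio of the two metrics. The expression
\[
 [P,Z]=\int u_Z\,\beta_P\wedge\Theta+\int u_P\,\alpha_Z\wedge\Theta
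\]
is symmetric and bilinear. In additive notation, the flag $A$ gives
$2M=[A,A]+[\det E-A,\det E-A]$. The two values of $M$ therefore differ by
$\pm[P,Z]$, where
\[
 P=A-B,\qquad Z=\det E-A-B.
\]

The wedge product is a nonzero section $\delta$ of $Z$. Put
$\gamma_h=-\ln\|\delta\|_h\in[0,\infty]$, and define $\gamma_g$ likewise. Let
$a,b$ be local generators of $A,B$. If $\gamma_h(x)>0$, then $a$ and $b$ are
not orthogonal at $x$, so $h(b-ca)<h(b)$ at $x$ for some $c\in\cH(x)$. By
density we may take $c$ to be a regular function near $x$. The inequality then
persists near $x$ and gives $h(b)=h(ca)$. By (M2), $\beta_P\wedge\Theta$
vanishes on $\{\gamma_h>0\}$. Likewise $\alpha_P\wedge\Theta$ vanishes on
$\{\gamma_g>0\}$. Since $u_Z=\gamma_g-\gamma_h$ at divisorial points,
\[
 \int u_Z\,\beta_P\wedge\Theta
 =\int\gamma_g\,(\beta_P-\alpha_P)\wedge\Theta
 =-\int\gamma_g\,dd^cu_P\wedge\Theta.
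\]

At a zero of $\delta$ we can choose $c$ so that $b-ca$ vanishes there. This
$c$ serves for both metrics, so $u_P=0$ near the zero set of $\delta$. By
compactness, $u_P$ is supported in $\{\gamma_g<T\}$ for some $T\in\Lambda$. The
function $\gamma=\min\{\gamma_g,T\}$ is a model function, and
$dd^c\gamma\wedge\Theta=\alpha_Z\wedge\Theta$ on $\{\gamma_g<T\}$ by (M2).
Hence
\[
 \int\gamma_g\,dd^cu_P\wedge\Theta=\int\gamma\,dd^cu_P\wedge\Theta
 =\int u_P\,\alpha_Z\wedge\Theta,
\]
and $[P,Z]=0$.
\end{proof}

\begin{corollary}\label{cor:rules}
For PL metrics $h,h',g$, a model function $f$, and a subbundle $F$, we have
$M(h,g)=M(h,h')+M(h',g)$ and
\begin{align}
 M(e^fh,h)&=\int f\,\bigl(c_1(E,h)-r\lambda\omega_0\bigr)\wedge\Theta
            +\tfrac r2D(f),\label{eq:scalar}\\
 M(h,g)&=M(h|_F,g|_F)+M(h/F,g/F),\label{eq:additive}\\
 M(h,g)+M(h',g)&=M(h\vee h',g)+M(h\wedge h',g).\label{eq:modular}
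\end{align}
The same $\lambda$ is used for all bundles in \eqref{eq:additive}.
\end{corollary}
\begin{proof}
The first two identities follow from \eqref{eq:M}. For \eqref{eq:additive},
choose a flag through $F$. For \eqref{eq:modular}, compute
$M(h\oplus h',g\oplus g)$ once from a direct summand and once from
\eqref{eq:diagonal}.
\end{proof}

For $E=\cO_X$ and $\lambda=0$, identity \eqref{eq:modular} gives
\begin{equation}\label{eq:markov}
 D(\max\{f,0\})\leq D(f).
\end{equation}

\section{Coercivity and the existence of minimizers}\label{sec:minimizers}

From now on $\lambda=\lambda(E)$. Fix a PL metric $h_0$ and write
$M(h)=M(h,h_0)$, or $M_\Theta(h)$ when $\Theta$ varies. By \eqref{eq:scalar},
$M(e^ah)=M(h)$ for $a\in\Lambda$. Changing $h_0$ changes $d(h,h_0)$ by a
bounded function, and changes $M$ by a constant that is bounded independently
of $\Theta$. The letter $C$ denotes positive constants independent of $h$.

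\begin{definition}\label{def:minimizer}
The bundle $E$ is \emph{coercive} for $\Theta$ if every PL metric satisfies
\begin{equation}\label{eq:coercive}
 N_\Theta(h):=\inf_{a\in\Lambda}\int d(e^ah,h_0)\,\omega_0\wedge\Theta
 \leq C\,(M_\Theta(h)+C).
\end{equation}
If $M$ is bounded below on PL metrics, put $\epsilon(h)=M(h)-\inf M$. A metric
$h$ is then a \emph{minimizer} if, for every test measure $\sigma$, there are
PL metrics $g_j$ on $E$ with $\epsilon(g_j)\to0$ and
$\int d(g_j,h)\,d\sigma\to0$.
\end{definition}

\subsection{The first variation}

\begin{lemma}\label{lem:variation}
Suppose that $M$ is bounded below. Let $h,h'$ be PL, let $F\subseteq E$ be
saturated of rank $k$, and let $f\geq0$ be a model function on $X$. Then
\begin{align}
 \int f\,\bigl(c_1(F,h)-k\lambda\omega_0\bigr)\wedge\Theta
 &\leq\bigl(2k\,\epsilon(h)D(f)\bigr)^{1/2},\label{eq:variation}\\
 D(\ell_E(h,h'))^{1/2}
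 &\leq(2r\epsilon(h))^{1/2}+(2r\epsilon(h'))^{1/2}.\label{eq:detclose}
\end{align}
\end{lemma}
\begin{proof}
Let $I(f)$ be the left side of \eqref{eq:variation}. Suppose first that $f$
vanishes near the locus where $F$ is not a subbundle. Then
$h\wedge e^{-f}h|_F$, extended by $h$ across that locus, is a PL metric on
$E$. By (E1), \eqref{eq:additive}, and \eqref{eq:scalar}, its energy is
$M(h)-I(f)+\frac k2D(f)$. Hence
\begin{equation}\label{eq:onesided}
 I(f)\leq\epsilon(h)+\tfrac k2D(f).
\end{equation}

In general, choose a nonzero section $s$ of some $L^m$ that vanishes on this
locus and has $\|s\|\leq1$. For $0<T\in\Lambda$ put
$v_T=\min\{-\ln\|s\|,T\}$. The form $m\omega_0-dd^cv_T$ is semipositive, so
\[
 D(v_T)\leq\int v_T\,(m\omega_0-dd^cv_T)\wedge\Theta\leq mVT.
\]
Fix $a\in\Lambda$ with $a>\sup f$, and put $f_j=\max\{f-v_{ja}/j,0\}$. These
functions vanish near the zeros of $s$ and converge boundedly to $f$ elsewhere.
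Thus $I(f_j)\to I(f)$ by (M3), while $\limsup D(f_j)\leq D(f)$ by
\eqref{eq:markov}. This proves \eqref{eq:onesided} for $f$. Applying it to the
positive rational multiples of $f$ gives \eqref{eq:variation}.

For $F=E$, formula \eqref{eq:scalar} gives \eqref{eq:variation} for every model
function $f$ on the variety carrying $E$, of either sign. Take
$f=\pm\ell_E(h,h')$ and add the inequalities for $h'$ and $h$ to obtain
\eqref{eq:detclose}.
\end{proof}

\begin{proposition}\label{prop:minHE}
Let $\omega$ have potential $\psi$, and let $\Theta=\omega^{n-1}$. If $h$ is a
minimizer, then $e^{-\lambda\psi}h$ is Hermite--Einstein for $\omega$. An
orthogonal sum of minimizers on bundles of equal slope is a minimizer.
\end{proposition}
\begin{proof}
Given $f\geq0$, choose $\sigma$ so that a multiple of it dominates
$|dd^cf\wedge\Theta|$. Take $g_j$ as in Definition~\ref{def:minimizer}. By
\eqref{eq:weak} we may pass to the limit in \eqref{eq:variation}, which gives
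$c_1(F,h)\wedge\Theta\leq k\lambda\,\omega_0\wedge\Theta$. Since $\psi$ is a
uniform limit of Fubini--Study potentials, multiplication by $e^{-\lambda\psi}$
preserves integrability and adds $k\lambda(\omega-\omega_0)\wedge\Theta$ to the
left side. This proves \eqref{eq:HE}.

By \eqref{eq:additive}, the infimum of $M$ on a direct sum is at least the sum
of the infima on the summands. Orthogonal sums approach this value, and the
second assertion follows.
\end{proof}

\subsection{Barriers and comparison of test measures}

\begin{lemma}\label{lem:barrier}
Let $A$ be a line bundle with a model metric, and put
$\tau=(c_1(A)-\lambda\omega_0)\wedge\Theta$. Suppose that $E$ is a subbundle
\textup(respectively, a quotient\textup) of $A^{\oplus R}$, with induced metric
$h^*$. Let $g$ be a PL metric with $g\leq h^*$ \textup(respectively,
$g\geq h^*$\textup), and put $w=d(g,h^*)$. Then
\[
 M(g,h^*)\geq\frac1{2R}D(w)-\int w\,d|\tau|.
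\]
\end{lemma}
\begin{proof}
Let $p$ be the orthogonal sum metric on $A^{\oplus R}$, and let $p'$ be
$p\wedge g$ (respectively, $p\vee g$). Then $M(p',p)=M(g,h^*)$ by
\eqref{eq:additive}. For the coordinate flag, the functions $u_i$ all have the
same sign, $\sum|u_i|=w$, and $\alpha_i\wedge\Theta=\tau$. Now use
\eqref{eq:M} and $D(w)\leq R\sum D(u_i)$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $E$ be a bundle on $X$, and let $B>0$. There is a constant $C$, independent
of $\Theta$, with the following property. If $\eta,\eta'$ are Fubini--Study
curvatures whose potentials are bounded by $B$, then every PL metric satisfies
\[
 \int d(h,h_0)\,\eta\wedge\Theta
 \leq C\Bigl(\int d(h,h_0)\,\eta'\wedge\Theta+M_\Theta(h)_++1\Bigr).
\]
\end{lemma}
\begin{proof}
Write $E$ as a subbundle of $(L^m)^{\oplus R}$ and as a quotient of
$(L^{-m})^{\oplus R}$. Let $h^-$ and $h^+$ be the metrics induced by the fixed
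metric on $L$, rescaled so that $h^+\leq h^-$. We may take $h_0=h^-$. Put
\[
 w=d(h,h_0),\qquad w^-=d(h\wedge h_0,h^-),\qquad w^+=d(h\vee h_0,h^+),
\]
so that $w=w^-+w^+-d(h^-,h^+)$. By \eqref{eq:modular},
\[
 M(h)=M(h\wedge h_0,h^-)+M(h\vee h_0,h^+)+M(h^+).
\]
Write $J(\eta)=\int w\,\eta\wedge\Theta$. The two measures $\tau$ of
Lemma~\ref{lem:barrier} are fixed multiples of $\omega_0\wedge\Theta$, so that
lemma gives
\[
 D(w)\leq C\,(M(h)_++J(\omega_0)+1),
\]
with $C$ independent of $\Theta$. If $\eta$ has potential $\psi$, then
$D(\psi)=\int\psi\,(\omega_0-\eta)\wedge\Theta\leq2BV$. Hence
\[
 |J(\eta)-J(\omega_0)|=|D(w,\psi)|\leq(2BV\,D(w))^{1/2}
 \leq\tfrac12J(\omega_0)+M(h)_++C.
\]
Apply this to $\eta'$ to bound $J(\omega_0)$, and then to $\eta$.
\end{proof}

\subsection{Upper limits of minimizing sequences}

\begin{lemma}\label{lem:limsup}
Let $h_1,h_2,\dots$ be PL metrics with $\epsilon(h_j)\leq4^{-j}$, and put
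$g_{l,k}=h_l\vee\dots\vee h_k$. Then $\epsilon(g_{l,k})\leq2\cdot4^{-l}$. If
$\sup_{l\leq k}\int d(g_{l,k},h_0)\,d\sigma<\infty$ for every test measure
$\sigma$, then $h=\lim_l\lim_kg_{l,k}$ exists almost everywhere for every
$\sigma$. Extended by $h_0$, it is a minimizer.
\end{lemma}
\begin{proof}
By \eqref{eq:modular}, $\epsilon(h\vee h')\leq\epsilon(h)+\epsilon(h')$, which
gives the first claim. The distance between comparable norms is the logarithm
of the ratio of their determinants. A monotone sequence of norms therefore
converges as soon as its log determinants are bounded. The metrics $g_{l,k}$
increase with $k$ and decrease with $l$. Apply the monotone convergence theorem
twice to $\ell_E(g_{l,k},h_0)$. It shows that both limits exist almost
everywhere, and that they are limits for the distance
$\int d(\cdot,\cdot)\,d\sigma$.
\end{proof}

\begin{theorem}\label{thm:existence}
Let $E$ be a bundle on $X$. If $E$ and $\cO_X$ are coercive for $\Theta$, then
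$E$ has a minimizer.
\end{theorem}
\begin{proof}
Put $\nu=\omega_0\wedge\Theta$. Applying coercivity of $\cO_X$ to the rational
multiples of a model function $f$ gives the Poincar\'e inequality
$\inf_a\int|f-a|\,d\nu\leq CD(f)^{1/2}$. If $f$ vanishes on a set of measure at
least $V/2$, then $|a|V/2\leq\int|f-a|\,d\nu$, and so
\begin{equation}\label{eq:poincare}
 \int|f|\,d\nu\leq3C\,D(f)^{1/2}.
\end{equation}

Choose $B$ such that $N_\Theta(h)<B$ whenever $\epsilon(h)\leq1$. Choose $h_j$
with $\epsilon(h_j)\leq4^{-j}$, scaled so that $\int d(h_j,h_0)\,d\nu\leq B$.
Fix $k$, and put $g_l=g_{l,k}$ and $a_l=\int\ell_E(g_l,h_0)\,d\nu$. Then
$a_k\leq B$. For $l<k$, choose $s$ with
$\int d(g_{l+1},e^sh_0)\,d\nu\leq B$. The function
\[
 w=d(g_{l+1},e^sh_0)+d(h_l,h_0)
\]
has integral at most $2B$.

If $s<4B/V$, then $g_l\leq e^{4B/V+w}h_0$, so $a_l\leq6rB$. If $s\geq4B/V$,
then $g_{l+1}\geq h_l$ on the set $\{w\leq s\}$, which has measure at least
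$V/2$. Thus $\ell_E(g_l,g_{l+1})$ vanishes on that set, and \eqref{eq:poincare}
and \eqref{eq:detclose} give $a_l\leq a_{l+1}+C2^{-l}$. Downward induction
shows that $a_l\leq6rB+C$ for all $l\leq k$.

Since $g_l\geq h_l$, we obtain $\int d(g_l,h_0)\,d\nu\leq a_l+2B$.
Lemma~\ref{lem:compare} then gives a bound for every test measure, and
Lemma~\ref{lem:limsup} applies.
\end{proof}

\section{Curves and Fubini--Study metrics}\label{sec:curves}

\subsection{Rounding a metric to a model}

In this subsection and the next, $K$ is algebraically closed and $X$ is a
curve. We use the structure theory of \cite{BPR}. Here $D(u)$ is the integral
of the squared slope of $u$ along the edges of a finite graph. In particular,
for fixed points $x,y$ of type $2$,
\begin{equation}\label{eq:holder}
 |u(x)-u(y)|^2\leq\operatorname{dist}(x,y)\,D(u).
\end{equation}
Choose a strictly semistable model $\cC$ on which $\omega_0$ is defined and $E$
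extends to a vector bundle $\cE_0$. Let $h_0$ be the metric of $\cE_0$. Let
$\Gamma$ be the skeleton of $\cC$, and $|\Gamma|$ its total length. The measure
$\omega_0$ is supported on the vertices of $\Gamma$, and the components of
$X^\an\setminus\Gamma$ are open discs.

\begin{lemma}\label{lem:discs}
For every PL metric $h$ there is a PL metric $h^\flat$ that agrees with $h$ on
$\Gamma$, has an orthonormal frame on each component of
$X^\an\setminus\Gamma$, and satisfies $M(h^\flat)\leq M(h)$.
\end{lemma}
\begin{proof}
Units have constant absolute value on discs. Using a semistable model adapted
to $h$, we see that $h$ has an orthonormal frame on all but finitely many
components. We treat the others one at a time. Let $U$ be one of them, with
boundary point $x$.

For $P\in U(K)$ there is a rational function $z_P$ with $|z_P(x)|=1$ whose
divisor on $U$ is $P$. Indeed, take a local equation for the closure of $P$ in
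a model for which $U$ is the residue class of a smooth point. By density,
$h_x$ has an orthonormal basis $e_1,\dots,e_r$ of rational sections.
Multiplying by functions $z_P$, we make them regular on $U$. If they are
dependent at $P\in U(K)$, choose a relation $\sum c_ie_i(P)=0$ with
$c_i\in K^\circ$ and some $c_j=1$, and replace $e_j$ by
$z_P^{-1}\sum c_ie_i$. This preserves orthonormality at $x$ and lowers the
number of zeros of $e_1\wedge\dots\wedge e_r$ in $U$. We end with a frame on
$U$.

Let $h'$ make this frame orthonormal on $U$ and agree with $h$ elsewhere. The
frame is $h$-orthonormal on all but finitely many discs attached at $x$. It is
therefore $h'$-orthonormal on an affinoid containing $U$, so $h'$ is PL. Compute
$M(h,h')$ with the flag given by the $e_i$. The functions $u_i$ vanish outside
$U$, and the measures $\alpha_i$ vanish on $U$. Hence
$M(h,h')=\frac12\sum D(u_i)\geq0$.
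\end{proof}

\begin{lemma}\label{lem:rounding}
Let $h$ be PL with $\det h=\det h_0$. There is a metric $h'$, induced by a
vector bundle on a semistable model, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $h'=h$ at the vertices of $\Gamma$, and $M(h')\leq M(h)+r|\Gamma|/2$;
\item $\ell_E(h',h_0)$ factors through the retraction onto $\Gamma$ and has
absolute value at most $r|\Gamma|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\ell_E(h^\flat,h_0)$ vanishes on $\Gamma$ and is constant on each
complementary disc, so it is zero. Choose a strictly semistable model that
dominates $\cC$ and is adapted to $h^\flat$. On the annulus of each edge of its
skeleton there is an orthogonal frame $(e_i)$, which we may take to be
rational by approximation. Each $\ln h^\flat(e_i)$ is an affine function of the
edge coordinate, with rational slope $a_i$. If the edge is not contained in
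$\Gamma$, then $h^\flat$ has an orthonormal frame on the annulus, so the $a_i$
are integers.

If the edge lies in $\Gamma$, replace $\ln h^\flat(e_i)$ by a piecewise affine
function with the same end values and with slopes $\lfloor a_i\rfloor$ and
$\lfloor a_i\rfloor+1$. The difference, extended by zero, is a model function
$u_i$ with slopes of absolute value at most one. For the flag given by the
$e_i$, the measures $\alpha_i$ of $h^\flat$ vanish on the annulus. Thus $M$
increases by $\frac12\sum D(u_i)$, which is at most $r/2$ times the length of
the edge.

Doing this for every edge in $\Gamma$ gives a PL metric $h'$ satisfying (i) and
(ii). On a strictly semistable model, a function with integer slopes and with
vertex values in $\ln|K^\times|$ is locally the logarithm of the absolute value
of a unit of the generic fiber. Hence $h'$ has orthonormal frames on a formal
open cover of a semistable model. They define a formal vector bundle, which is
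algebraic by formal GAGA.
\end{proof}

\subsection{Coercivity on curves}

\begin{proposition}\label{prop:curve}
Let $E$ be stable, and let $S$ be a finite set of points of type $2$. Every PL
metric satisfies
\[
 \inf_{a\in\Lambda}\max_Sd(e^ah,h_0)\leq C\,(M(h)+C).
\]
\end{proposition}
\begin{proof}
Put $u=\ell_E(h,h_0)/r$. The measure $c_1(E,h_0)-r\lambda\omega_0$ has mass
zero, so \eqref{eq:scalar} and \eqref{eq:holder} give
\[
 M(h)\geq M(e^{-u}h)+\tfrac14D(u)-C.
\]
The oscillation of $u$ on $S$ is at most $CD(u)^{1/2}$. It therefore suffices
to prove $d(h,h_0)(x)\leq C(M(h)+C)$ for $x\in S$ and $\det h=\det h_0$. We may
assume that $x$ is a vertex of $\Gamma$.

Twisting by a large, divisible power of the metrized bundle $L$ does not change
$M$. By \cite[Theorem~4.4.1]{HL} we may thus assume that $H^1(E)=0$,
$R:=h^0(E)>0$, and
\begin{equation}\label{eq:gieseker}
 h^0(F)<\frac{\rk F}{r}R\qquad\text{whenever }F\subseteq E,\ 0<\rk F<r.
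\end{equation}

\emph{Step 1: the determinant of cohomology.} Take $h'$ from
Lemma~\ref{lem:rounding}, and let $\cE$ be its model. Choose a semistable model
$\cC'$ dominating $\cC$ on which a flag of $E$ extends to flags of subbundles
in both $\cE$ and $\cE_0$. The determinant of cohomology of a model is a
lattice in that of its generic fiber. Write $\chi$ for the logarithm of the
norm that it gives to a fixed generator.

Let $\cL,\cL'$ be two models of a line bundle, and let $e^u$ be the ratio of
the metric of $\cL'$ to that of $\cL$. Deligne's isomorphism
$(\det R\Gamma\cL)^2\simeq\langle\cL,\cL\otimes K_{\cC'}^{-1}\rangle
\otimes(\det R\Gamma\cO)^2$ \cite{De} and the change of metric formula for
Deligne pairings \cite[Section~8]{BE} give
\[
 \chi(\cL')-\chi(\cL)
 =\int u\,\bigl(c_1(\cL)-\tfrac12c_1(K_{\cC'})\bigr)+\tfrac12D(u).
\]
Here $K_{\cC'}$ is the relative dualizing sheaf. Summing over the flag,
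\[
 \chi(\cE)-\chi(\cE_0)
 =M(h')+\int\ell_E(h',h_0)\bigl(\lambda\omega_0-\tfrac12c_1(K_{\cC'})\bigr).
\]
The retraction onto $\Gamma$ carries $c_1(K_{\cC'})$ to $c_1(K_\cC)$, so the
last integral is bounded by Lemma~\ref{lem:rounding}(ii). The number
$\chi(\cE_0)$ does not depend on $\cC'$, because $\cC'\to\cC$ contracts only
trees of rational curves.

Let $p$ and $p_0$ be the norms on $H^0(E)$ given by the lattices $H^0(\cE)$ and
$H^0(\cE_0)$. Choose a basis $s_1,\dots,s_R$ that is $p_0$-orthonormal and
$p$-orthogonal, ordered so that $w_i=\ln p(s_i)$ increases. Since $H^1(\cE)$ is
torsion, the lattice $\det R\Gamma\cE$ is contained in $\det H^0(\cE)$. We
conclude that
\begin{equation}\label{eq:minkowski}
 \sum_iw_i\leq M(h)+C.
\end{equation}
Moreover, $h_x(s_i)\leq e^{w_i}$ and $h_{0,x}(s_i)\leq1$.

\emph{Step 2: a uniform form of stability.} For $0\leq k<r$ put
$j_k=\max\{1,\lceil kR/r\rceil\}$. By \eqref{eq:gieseker}, a subspace
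$W\subseteq H^0(E)$ of dimension $j_k$ generates a subsheaf of rank greater
than $k$. Thus $\bigwedge^{k+1}W\to H^0(\bigwedge^{k+1}E)$ defines a nowhere
vanishing map of bundles on the Grassmannian. The analytic Grassmannian is
compact, so the norm of this map is bounded below. Hence there is $c>0$,
independent of $h$, such that some $k+1$ of the sections $s_1,\dots,s_{j_k}$
have a wedge product of $h_{0,x}$-norm at least $c$.

By Cramer's rule, $h_x\leq c^{-1}e^{w_{j_k}}h_{0,x}$ on the span of these
sections over $\cH(x)$. The minimax description of the relative spectrum gives
\begin{equation}\label{eq:spectrum}
 \rho_{k+1}\leq w_{j_k}+C.
\end{equation}

\emph{Step 3: summing the gaps.} In the expression
$\frac rR\sum_iw_i-\sum_kw_{j_k}$, the gap $w_{j+1}-w_j$ has coefficient
\[
 \frac{r(R-j)}R-\#\{k:j_k>j\}
 =1-\Bigl(\frac{rj}R-\Bigl\lfloor\frac{rj}R\Bigr\rfloor\Bigr)\geq\frac1R.
\]
Since $\sum\rho_i=0$, \eqref{eq:spectrum} gives $\sum_kw_{j_k}\geq-C$.
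Consequently $0\leq w_R-w_1\leq r\sum w_i+C$. Also $w_1\leq R^{-1}\sum w_i$, so
\eqref{eq:minkowski} gives $w_R\leq C(M(h)+C)$. Finally,
$d(h,h_0)(x)\leq2r\rho_r\leq2r(w_R+C)$.
\end{proof}

\subsection{Restriction to a generic curve}

We return to arbitrary $K$ and $X$.

\begin{theorem}\label{thm:FS}
Let $\Theta$ be a product of Fubini--Study curvatures, and let $E$ be a stable
bundle on a modification of $X$. Then $E$ is coercive for $\Theta$. Moreover,
$M$ has a minimizing sequence $(h_j)$ of PL metrics for which the functions
$d(h_j,h_0)$ are uniformly bounded.
\end{theorem}
\begin{proof}
Let the $i$th factor of $\Theta$ be defined by sections $s_{ij}$ of $L^{k_i}$.
Passing to monomials and adding small sections does not change the metric. We
may therefore assume that the $s_{ij}$ span $H^0(L^{k_i})$, and choose the
$k_i$ successively as large as we wish. Let $K_1$ be the completed algebraic
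closure of $K(t_{ij})$ with the Gauss norm. The equations
$\sum_jt_{ij}s_{ij}=0$ define the geometric generic complete intersection curve
$Z\subseteq X_{K_1}$. It is smooth and connected. It avoids every subset of
codimension two defined over $K$, so it lifts to every modification. By the
Mehta--Ramanathan theorem \cite[Theorem~7.2.8]{HL}, we may assume that $E|_Z$
is stable.

For every model form $\alpha$ on a modification,
\begin{equation}\label{eq:crofton}
 k_1\cdots k_{n-1}\;\alpha\wedge\Theta
 \quad\text{is the image of the measure }\alpha|_Z\text{ in }X^\an.
\end{equation}
To see this, extend scalars to make $K$ algebraically closed. Take a model with
reduced special fiber on which $\alpha$ is defined and the $s_{ij}$ generate
line bundles. The reductions of the $t_{ij}$ are algebraically independent, so
our equations cut each component of the special fiber in its generic complete
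intersection. The generic points of this intersection lie over the generic
point of the component. The masses of both measures at the corresponding point
of $X^\an$ are thus the degree of $\alpha$ on this intersection.

By \eqref{eq:crofton}, $M(h|_Z)=k_1\cdots k_{n-1}M(h)$. Let $S$ be a finite
union of supports of measures $\alpha\wedge\Theta$. It lies in the image of a
finite set of points of type $2$ of $Z^\an$, so Proposition~\ref{prop:curve}
gives
\[
 \inf_a\max_Sd(e^ah,h_0)\leq C(M(h)+C).
\]
In particular, $E$ is coercive.

Choose a subbundle metric $h^-$ and a quotient metric $h^+$ as in
Lemma~\ref{lem:barrier}, and let $S$ contain the supports of both measures
$\tau$. Take a minimizing sequence $(h_j)$ that is bounded on $S$. After
rescaling $h^\pm$, we have $h^-\leq h^+$ everywhere and $h^-\leq h_j\leq h^+$
on $S$. Lemma~\ref{lem:barrier} gives $M(h_j\wedge h^-)\geq M(h^-)$, so
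$M(h_j\vee h^-)\leq M(h_j)$ by \eqref{eq:modular}. In the same way, taking the
meet with $h^+$ does not increase $M$. The metrics $(h_j\vee h^-)\wedge h^+$
form the required sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
One direction is Lemma~\ref{lem:easy}. Let $E$ be semistable. On a suitable
modification, a Jordan--H\"older filtration becomes a filtration by subbundles
with stable quotients of slope $\lambda$. We show by induction on its length
that $M$ has a uniformly bounded minimizing sequence there.
Theorem~\ref{thm:FS} treats length one; when $n=1$, the product $\Theta$ is
empty.

Suppose that $(h_j')$ and $(h_j'')$ are such sequences on $F$ and $E/F$. Both
bundles have slope $\lambda$, so we may rescale to arrange $h_j'\leq h_0|_F$
and $h_j''\geq h_0/F$ for all $j$. The metrics $(h_0\vee h_j'')\wedge h_j'$ are
uniformly bounded, and they induce $h_j'$ and $h_j''$ by (E1) and (E2). They
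form a minimizing sequence by \eqref{eq:additive}. Lemma~\ref{lem:limsup} and
Proposition~\ref{prop:minHE} now give a bounded Hermite--Einstein metric. By
(M3), we may redefine it on the center of the modification to obtain one on
$X$.

Suppose that $n=1$. By \eqref{eq:detclose} and \eqref{eq:holder}, the functions
$\ell_E(g_{l,k},h_0)$ in Lemma~\ref{lem:limsup} are equicontinuous on $\Gamma$.
Both monotone limits are therefore uniform on $\Gamma$, and some minimizing
sequence $(g_j)$ is uniformly Cauchy there. Apply the maximum principle to the
transition matrices between the orthonormal frames of Lemma~\ref{lem:discs},
and to their inverses. It shows that the minimizing sequence $(g_j^\flat)$ is
uniformly Cauchy on all of $X^\an$. Its limit is a continuous minimizer, and
Proposition~\ref{prop:minHE} applies.
\end{proof}

\section{Uniform coercivity and change of K\"ahler metric}\label{sec:uniform}

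In this section $K$ is discretely valued of residue characteristic zero, and
$E$ is a stable bundle on $X$.

\begin{theorem}\label{thm:uniform}
For every $B>0$ there is a constant $C$ such that \eqref{eq:coercive} holds for
$\Theta=\omega^j\wedge\omega_0^{n-1-j}$, for all $0\leq j\leq n-1$ and all
continuous semipositive $\omega$ whose potential is bounded by $B$.
\end{theorem}

Both sides of \eqref{eq:coercive} are unchanged by ground field extension. We
may therefore assume that $K=k((t))$ with $k$ algebraically closed, and we
normalize $\ln|t|=-1$. The proof replaces the factors of $\Theta$ one at a
time. Fix $1\leq j\leq n-1$, and put
\[
 \Xi=\omega^{j-1}\wedge\omega_0^{n-1-j},\qquad
 \Theta=\omega\wedge\Xi,\qquad \Theta'=\omega_0\wedge\Xi.
\]

\subsection{Reflexive models on a ramified cover}

Fix a PL metric $h$. Let $\cX$ be a regular projective model adapted to $h$,
whose special fiber $\sum b_iY_i$ has simple normal crossings. Assume that
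$\omega_0$ comes from a semiample $\Q$-line bundle $\cL_0$ on $\cX$, and that
$\omega$ comes from an \emph{ample} one, $\cL$. We also write $\Theta$ and
$\Xi$ for the corresponding products of divisor classes and for their
pullbacks. Let $x_i$ be the divisorial point of $Y_i$, and let $f_i$ be the
model function of $Y_i$. Then $f_i(x_l)=\delta_{il}/b_i$ and $\sum b_if_i=1$.

For every sufficiently divisible $m$, Kawamata's construction
\cite[Theorem~1-1-1]{KMM} gives a finite Galois cover $\pi:\cY\to\cX$. Its
group $G$ is abelian and killed by $m$, the scheme $\cY$ is regular, and
$\pi^*Y_i=mD_i$ with $D_i$ smooth. The construction applies over $k[[t]]$,
since its auxiliary very ample divisors need only be transverse to each other
and to the strata of the special fiber. The group $G$ permutes the components
of $D_i$ transitively. Put $v_i=D_i\cdot\cL\cdot\Theta$. Then
\begin{equation}\label{eq:masses}
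 \omega\wedge\Theta=\sum_i\nu_i\delta_{x_i},\qquad
 \nu_i=\frac{mb_iv_i}{|G|},\qquad\sum_i\nu_i=V.
\end{equation}
We have $v_i=|G|m^{-1}Y_i\cdot\cL\cdot\Theta$, whereas
$D_i^2\cdot\Theta=|G|m^{-2}Y_i^2\cdot\Theta$. We may thus choose $m$ so large
that
\begin{equation}\label{eq:normalsmall}
 |D_i^2\cdot\Theta|\leq v_i\qquad\text{whenever }v_i>0.
\end{equation}

A \emph{$G$-model} is a $G$-equivariant reflexive sheaf $\cE$ on $\cY$ whose
generic fiber is $\pi^*E$. It is locally free outside a vertical subset of
codimension at least three, and each $\cE|_{D_i}$ is torsion-free. On a
suitable vertical blow-up, its pullback modulo torsion is a vector bundle
$\cV$, which defines a metric on $\pi^*E$.

\begin{lemma}\label{lem:descent}
This metric is the pullback of a PL metric $h_\cE$ on $E$. If $m$ is
sufficiently divisible, then $h=h_\cE$ for some $G$-model $\cE$.
\end{lemma}
\begin{proof}
Twisting by an ample bundle from $\cX$, we may assume that $\cE$ is generated
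by finitely many global $G$-eigensections. Over $K$ we have
$\pi_*\cO=\bigoplus_\chi A_\chi^{-1}$ for line bundles $A_\chi$, which we equip
with model metrics. An eigensection has the form $y_\chi\,\pi^*s$. Here $s$ is
a section of $E\otimes A_\chi^{-1}$, and $y_\chi$ is the tautological section
of $\pi^*A_\chi$, whose $m$th power comes from $X$.

At each point, the metric of $\cE$ is the largest norm for which every
$\pi^*s$ has norm at most $\|y_\chi\|^{-1}$. The norms of the $\pi^*s$ are
bounded, so we may replace $\|y_\chi\|$ in this description by
$\max\{\|y_\chi\|,|t|^a\}$ for a large integer $a$. The logarithm of this
function is pulled back from a model function on $X$. Thus the metric is pulled
back from a quotient metric on $E$ of a sum of line bundles with model metrics.
This quotient metric is PL by Lemma~\ref{lem:operations}.

On a formal open cover of $\cX$, the weights of the orthogonal frames of $h$
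are given by vertical $\Q$-divisors. These become integral on $\cY$ when $m$ is
sufficiently divisible. Then $\pi^*h$ has local orthonormal frames, which
define a locally free $G$-model.
\end{proof}

For a sheaf $\cG$ on $D_i$, put $\ch^\lambda(\cG)=\ch(\cG)e^{-\lambda\cL_0}$
and $\deg\cG=\ch_1^\lambda(\cG)\cdot\Theta$. Fix a flag in the generic fiber of
$E$. For a PL metric $g$, let $\beta_1,\dots,\beta_r$ be the curvatures of its
graded pieces minus $\lambda\omega_0$, and put
$\ch^\lambda_2(g)=\frac12\sum\beta_a^2$.

\begin{lemma}\label{lem:intersection}
Let $\cE$ be a $G$-model. Let $Q$ be a $G$-equivariant torsion-free quotient of
$\cE|_{D_i}$ of rank $q$. Then $\cE_1=\ker(\cE\to Q)$ is a $G$-model, and
\begin{align}
 |G|\,M_\Theta(h_{\cE_1},h_\cE)&=\deg Q-\tfrac q2D_i^2\cdot\Theta,
   \label{eq:hecke}\\
 |G|\int d(h_{\cE_1},h_\cE)\,\omega\wedge\Theta&=qv_i,\label{eq:step}\\
 |G|\int f_i\,\ch_2^\lambda(h_\cE)\wedge\Xi
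   &=m\,\ch_2^\lambda(\cE|_{D_i})\cdot\Xi.\label{eq:ch2}
\end{align}
\end{lemma}
\begin{proof}
The sheaf $\cE_1$ is reflexive because the associated points of $Q$ have
codimension one. The function $d(h_{\cE_1},h_\cE)$ equals $q/(mb_i)$ at $x_i$
and vanishes at the other $x_l$. With \eqref{eq:masses}, this gives
\eqref{eq:step}.

For the other formulas we use localized Chern characters
\cite[Sections~18.1 and 20.1]{Fulton}. Choose a projective birational
$p:\cY'\to\cY$ on which $\cE_1\subseteq\cE$ give vector bundles
$\cV_1\subseteq\cV$, and on which the flag extends to flags of subbundles in
both. The localized Chern character of $\cV_1\to\cV$ is the sum of those of the
graded pieces $\mathcal A(-W)\to\mathcal A$, where $W$ is a vertical divisor.
After twisting, such a piece contributes
$W\cdot(c_1(\mathcal A)-\lambda\cL_0)-\frac12W^2$ in degree two. Comparison with
\eqref{eq:M} shows that the left side of \eqref{eq:hecke} is the degree against
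$\Theta$ of the localized class $\ch_2^\lambda(\cV_1\to\cV)$.

The pushforward of this class to the special fiber of $\cY$ has dimension
$n-1$. It can therefore be computed after removing a subset of codimension
three in $\cY$. We may then assume that $\cE_1\to\cE$ is a locally free
resolution of a vector bundle $Q$ on $D_i$. Riemann--Roch for this embedding
gives the localized character
$\ch^\lambda(Q)\operatorname{td}(\cO(D_i))^{-1}\cap[D_i]$, and \eqref{eq:hecke}
follows.

The left side of \eqref{eq:ch2} is $m\,p^*D_i\cdot\ch_2^\lambda(\cV)\cdot\Xi$.
The codimension two classes $p_*\ch^\lambda_2(\cV)$ and $\ch^\lambda_2(\cE)$ on
the regular scheme $\cY$ agree outside codimension three, so they are equal.
Intersect them with $D_i$. Since $\cE$ is torsion-free, its derived restriction
to $D_i$ is $\cE|_{D_i}$, which proves \eqref{eq:ch2}.
\end{proof}

\subsection{Metrics of bounded mean curvature}

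We use Bogomolov's inequality in the following form
\cite[Theorem~3.2]{Langer}. Let $H_1,\dots,H_{n-1}$ be nef divisors on a smooth
projective $n$-fold in characteristic zero, with numerically nontrivial
product. If a torsion-free sheaf $\cG$ is semistable for
$H_1\cdots H_{n-1}$, then
\[
 \bigl(\ch_1(\cG)^2-2\rk\cG\,\ch_2(\cG)\bigr)\cdot H_2\cdots H_{n-1}\geq0.
\]
The left side is unchanged when $\ch$ is replaced by $\ch^\lambda$.

\begin{proposition}\label{prop:regularize}
In the situation above, suppose that the potential $\psi$ of $\omega$ is
bounded by $B$. There is a PL metric $h'$ such that
\begin{align}
 M_\Theta(h')+\int d(h,h')\,\omega\wedge\Theta&\leq M_\Theta(h)+1,
   \label{eq:prox}\\
 |M_{\Theta'}(h')-M_\Theta(h')|&\leq CB.\label{eq:transfer}
\end{align}
The constant $C$ does not depend on $h$, $\omega$, or $\cX$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:FS}, the function
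\[
 \Phi(\cE)=M_\Theta(h_\cE)+\int d(h,h_\cE)\,\omega\wedge\Theta
\]
is bounded below on $G$-models. Choose $0<\delta\leq1$ with
$|G|\delta\leq v_i/2$ whenever $v_i>0$. Choose $\cE$ with
$\Phi(\cE)\leq\inf\Phi+\delta$, and put $h'=h_\cE$. By
Lemma~\ref{lem:descent}, the metric $h$ is a competitor, so \eqref{eq:prox}
holds.

\emph{Step 1: bounds on slopes.} Suppose that $v_i>0$. The
Harder--Narasimhan filtrations of $\cE$ on the components of $D_i$, taken with
respect to $\Theta$, form a $G$-equivariant filtration of $\cE|_{D_i}$. We
claim that its graded pieces $\cG_a$ satisfy
\begin{equation}\label{eq:slopes}
 |\deg\cG_a|\leq2v_i\rk\cG_a.
\end{equation}
Let $Q$ be the last piece, of rank $q$. Compare $\Phi$ at $\cE$ and at
$\ker(\cE\to Q)$. By \eqref{eq:hecke}, \eqref{eq:step}, and the triangle
inequality,
\[
 -|G|\delta\leq\deg Q-\tfrac q2D_i^2\cdot\Theta+qv_i.
\]
With \eqref{eq:normalsmall}, this gives $\deg Q\geq-2qv_i$.

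Next let $P$ be the first piece, of rank $s$. Let $\cE_1\subseteq\cE$ be its
inverse image, and put $\cE_2=\cE_1(D_i)$. Then $\cE$ is the kernel of a
surjection $\cE_2\to P(D_i)$. Apply Lemma~\ref{lem:intersection} to $\cE_2$,
and compare $\Phi$ at $\cE$ and $\cE_2$. This gives
\[
 \deg P+\tfrac s2D_i^2\cdot\Theta\leq sv_i+|G|\delta,
\]
so $\deg P\leq2sv_i$. This proves \eqref{eq:slopes}.

\emph{Step 2: a bound on the second Chern character.} Bogomolov's inequality
and the Hodge index inequality on each component of $D_i$ give
\[
 \ch_2^\lambda(\cG_a)\cdot\Xi
 \leq\frac{\ch_1^\lambda(\cG_a)^2\cdot\Xi}{2\rk\cG_a}
 \leq\frac{(\deg\cG_a)^2}{2v_i\rk\cG_a}\leq2v_i\rk\cG_a.
\]
Here we have used that all components of $D_i$ contribute equally to each
intersection number. Summing over $a$,
\begin{equation}\label{eq:bogomolov}
 \ch_2^\lambda(\cE|_{D_i})\cdot\Xi\leq2rv_i.
\end{equation}
This also holds when $v_i=0$. Indeed, $D_i\cdot\Xi$ is represented by an
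effective cycle, because the factors of $\Xi$ are semiample. Its degree for the
ample class $\cL$ is $v_i$, so in that case it is zero.

Put $\gamma_i=b_i\int f_i\,\ch_2^\lambda(h')\wedge\Xi$. By \eqref{eq:ch2},
\eqref{eq:bogomolov}, and \eqref{eq:masses}, we have $\gamma_i\leq2r\nu_i$. The
sum $\gamma=\sum\gamma_i$ is the degree of $\ch(E)e^{-\lambda L}\cdot L^{n-2}$,
which depends only on $E$ and $L$. Therefore
\[
 \sum_i|\gamma_i|\leq4rV+|\gamma|,
\]
however many components the special fiber has.

\emph{Step 3: comparison of the functionals.} We have
$\Theta-\Theta'=dd^c\psi\wedge\Xi$. Integration by parts in \eqref{eq:M} gives
\[
 M_\Theta(h')-M_{\Theta'}(h')
 =\int\psi\,\bigl(\ch_2^\lambda(h_0)-\ch_2^\lambda(h')\bigr)\wedge\Xi.
\]
The total variation of $\ch_2^\lambda(h_0)\wedge\Xi$ is bounded independently
of $\omega$. Both $\cL$ and $\cL_0$ live on $\cX$, so
$\psi=\sum\psi(x_i)b_if_i$. The term containing $h'$ is thus
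$-\sum\psi(x_i)\gamma_i$, and \eqref{eq:transfer} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
We use induction on $j$, for all $B$ at once. The case $j=0$ is
Theorem~\ref{thm:FS}. Let $j\geq1$, and fix a PL metric $h$. Both sides of
\eqref{eq:coercive} are continuous under uniform convergence of the potential
of $\omega$, so we may assume that $\omega$ is Fubini--Study. By resolution of
singularities, some vertical blow-up $\cX$ of an ample model of $(X,L)$ is
regular, has simple normal crossings, is adapted to $h$, and carries $\omega$
and $\omega_0$. It also carries an ample $\Q$-model of $L$. A convex
combination of $\omega$ with a small proportion of this model is ample. After
increasing $B$ by one, we may thus assume that
Proposition~\ref{prop:regularize} applies.

Take $h'$ from that proposition. All constants below are independent of $h$ and
$\omega$. The induction hypothesis and \eqref{eq:transfer} give
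\[
 0\leq N_{\Theta'}(h')\leq C\,(M_\Theta(h')+C).
\]
In particular, $M_\Theta(h')\geq-C$, and then $M_\Theta(h)\geq-C$ by
\eqref{eq:prox}. Choose a constant $C_1$ such that $T=M_\Theta(h)+C_1\geq1$. By
\eqref{eq:prox} and \eqref{eq:transfer}, the quantities
\[
 M_\Theta(h)_+,\quad M_\Theta(h')_+,\quad M_{\Theta'}(h')_+,\quad
 N_{\Theta'}(h'),\quad \int d(h,h')\,\omega\wedge\Theta
\]
are all at most $CT$. Rescale $h$ and $h'$ by a common constant so that
$\int d(h',h_0)\,\omega_0\wedge\Theta'\leq CT$.

We now apply Lemma~\ref{lem:compare} three times. Applied to $h'$ and
$\Theta'$, it bounds the integral of $d(h',h_0)$ against
$\omega\wedge\Theta'=\omega_0\wedge\Theta$ by $CT$. Applied to $h'$ and
$\Theta$, it then gives the same bound against $\omega\wedge\Theta$. The
triangle inequality yields $\int d(h,h_0)\,\omega\wedge\Theta\leq CT$. A last
application, to $h$ and $\Theta$, gives $N_\Theta(h)\leq CT$.
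\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The second implication is Lemma~\ref{lem:easy}. For the first, by
Proposition~\ref{prop:minHE} it suffices to find a minimizer for
$\Theta=\omega^{n-1}$ when $E$ is stable. In case (A),
Theorem~\ref{thm:uniform} shows that $E$ and $\cO_X$ are coercive, and
Theorem~\ref{thm:existence} applies. In case (B), combine
Theorem~\ref{thm:FS} with Lemma~\ref{lem:limsup}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Graded reductions and Langton's theorem}

Let $h$ be PL and let $\omega$ be Fubini--Study. Both sides of \eqref{eq:HE}
are then supported on finitely many divisorial points. The mass of
$c_1(F,h)\wedge\omega^{n-1}$ at such a point $x$ depends only on the graded
reduction of $F\otimes\cH(x)$ inside that of $(E\otimes\cH(x),h_x)$. Indeed, if
$F$ and $F'$ have the same reduction, then generators of their determinants
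have proportional initial forms. The determinants are then isometric near $x$,
as in the proof of Proposition~\ref{prop:flag}, and (M2) applies. By density of
rational sections, every graded subspace is the reduction of some $F$.

These masses thus define a degree on graded subspaces. The metric $h$ is
Hermite--Einstein exactly when its graded reduction at every divisorial point
$x$ is semistable, of slope $\lambda\,\omega^n(\{x\})$. This is the counterpart
for bundles of the harmonicity condition in \cite[Definition~6.20]{HKKP}.

Suppose that $\omega$ comes from an ample bundle $\cL$ on a smooth model $\cX$,
and that $h$ comes from a vector bundle $\cE$ on $\cX$. Extend $F$ to a
subbundle on a model $p:\cX'\to\cX$ of a modification. The mass at the point of
the special fiber $\cX_s$ is the degree of a saturated subsheaf of $\cE_s$. On
any other component, $p^*\cL^{n-1}$ is represented by curves contracted by $p$.
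The bundle $p^*\cE$ is trivial on these curves, so the mass is nonpositive.
Hence $h$ is Hermite--Einstein if and only if $\cE_s$ is semistable.

In particular, let $X$ be a curve over a discretely valued field, and suppose
that $E$ is stable but $\cE_s$ has a proper quotient bundle of the same slope.
The elementary modification along this quotient also has semistable reduction.
It gives a second Hermite--Einstein metric, which is not proportional to $h$.

\subsection{A minimizer that comes from no model}

Let $X$ be a Tate curve over an algebraically closed field, whose skeleton is a
circle of length $b$. Let $P,Q\in X(K)$ retract to points that divide the
circle into arcs of lengths $a$ and $b-a$, and put $E=\cO(P-Q)$. By
Lemma~\ref{lem:easy}, a Hermite--Einstein metric on $E$ has zero curvature, as
does the classical N\'eron metric. For such a metric, the function $\ln h(1)$
is affine on both arcs, and its slope jumps by $\pm1$ at their ends. Its slopes
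therefore have absolute values $1-a/b$ and $a/b$. They are not integers, so $h$
comes from no line bundle on any model, even after extending $K$. If $a/b$ is
irrational, $h$ is not even PL. Thus the limit in Lemma~\ref{lem:limsup} cannot
be avoided.

\subsection{The Calabi--Yau metric}

Let $X$ be the generic fiber over $K=\mathbb C((t))$ of an algebraic polarized
degeneration of Calabi--Yau manifolds. Boucksom, Favre, and Jonsson \cite{BFJ}
construct a continuous semipositive metric on $L$ whose measure $\omega^n$ is a
prescribed Lebesgue measure of mass $V$ on the essential skeleton. Case (A) of
Theorem~\ref{thm:main} requires no further regularity of this metric. Hence
every polystable bundle on $X$ has a Hermite--Einstein metric for the
non-Archimedean Calabi--Yau metric.

\end{document}
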